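# The Taylor tower of long knots: coherent E₂-evaluation and integral universality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Koytcheff and Zhang constructed a cactus action on the Taylor tower of framed long knots and showed that evaluation preserves the resulting homology operations. We prove that evaluation is a homotopy coherent map of $E_2$-algebras from Budney's action to theirs. For classical knots we also determine the induced homomorphism on components. This proves the Budney–Conant–Scannell–Sinha conjecture: the $n$-th stage is the universal additive Vassiliev invariant of type $\le n-1$ over $\mathbb Z$, for every $n$.

## 1. Introduction

Let $I=[-1,1]$. Let $\mathcal K_d^{fr}$ be the space of self-embeddings of $\mathbb R\times D^{d-1}$ that are the identity outside $I\times D^{d-1}$.

For a compact connected oriented 3-manifold $M$ with nonempty boundary, let $\mathcal K(M)$ be the space of neat embeddings $I\to M$ that agree with a fixed arc near $\partial I$. Put $\mathcal K=\mathcal K(I^3)$. Each of these spaces has evaluation maps $ev_n$ to the stages $T_n$ of its Goodwillie–Weiss tower.

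Let $\mathcal V_n\subset\mathbb Z[\pi_0\mathcal K(M)]$ be spanned by the alternating sums of resolutions of singular knots with $n$ transverse double points. An invariant has *type* $\le n-1$ if it vanishes on $\mathcal V_n$. Write $\sim_n$ for Goussarov–Habiro $n$-equivalence. It is generated by simple tree clasper surgeries of degree $n$ [H], or equivalently by capped grope cobordisms of degree $n$ [CT].

### Previous results

**Operad actions.** Budney [B] constructed a little 2-cubes action on $\mathcal K_d^{fr}$. Budney, Conant, Koytcheff and Sinha [BCKS] made $ev_n$ an $E_1$-map.

Koytcheff and Zhang [KZ, Theorem A] constructed an action of the operad $\mathcal P$ of projective spineless cacti on a model $\widetilde{AM}{}_n^{fr}$ of $T_n\mathcal K_d^{fr}$. They showed that $ev_n$ preserves products, Browder brackets and Dyer–Lashof operations. Their comparison uses a separate homotopy in each arity, and passes through spaces that do not form an operad. It does not give an $E_2$-map.

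The deloopings of [T, BW] and the monoidal framework of [KK] use other constructions. To my knowledge, they have not been used to compare Budney's action with the cactus action.

**Components.** The motivation for [BCKS] and [KZ] is the conjecture of Budney, Conant, Scannell and Sinha [BCSS] that $ev_n$ induces an isomorphism
$$\pi_0\mathcal K/\!\sim_n\ \longrightarrow\ \pi_0T_n\mathcal K .$$
This homomorphism is well defined by [BCKS] and surjective by Kosanović [Ko]. By [Ko] and Boavida de Brito–Horel [BH], it is an isomorphism over $\mathbb Q$, over $\mathbb Z_p$ for $n\le p+2$, and over $\mathbb Z$ for $n\le7$. Volić [V] had shown, using configuration space integrals, that real invariants of type $n$ factor through stage $2n$.

### New results

Operads have no arity zero, as in [KZ]. Let $\mathcal C$ be the operad of little squares with pairwise disjoint closed images. Its inclusion in the little 2-cubes operad is an equivalence.

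We describe coherent maps by bimodules. A **coherent $E_2$-map** from a $\mathcal C$-algebra $Y$ to a $\mathcal P$-algebra $X$ consists of the following data.

1. A $\mathcal P$–$\mathcal C$-bimodule $\mathcal B$ and a point $u\in\mathcal B(1)$, such that the maps $\mathcal C(m)\to\mathcal B(m)\leftarrow\mathcal P(m)$ given by acting on $u$ are weak equivalences.
2. $\Sigma_m$-invariant maps $E:\mathcal B(m)\times Y^m\to X$ satisfying, for $c_i\in\mathcal C$ and $C\in\mathcal P$,
$$E(b\circ(c_1,\dots,c_m);\mathbf y_1,\dots,\mathbf y_m)=E(b;c_1\mathbf y_1,\dots,c_m\mathbf y_m),$$
$$E(C\circ(b_1,\dots,b_k);\mathbf y_1,\dots,\mathbf y_k)=C\big(E(b_1;\mathbf y_1),\dots,E(b_k;\mathbf y_k)\big).$$

Its underlying map is $E(u;-)$.

Such a map can be made strict. Pass to singular complexes. If $\mathcal B$ is $\Sigma$-free, as ours is, there are weak equivalences of bar constructions
$$Y\leftarrow B(\mathcal C,\mathcal C,Y)\to B(\mathcal B,\mathcal C,Y).$$
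The last object is a $\mathcal P$-algebra, and $E$ gives a strict $\mathcal P$-map from it to $X$.

**Theorem 1.** *Let $d\ge3$. For every $n$ there is a coherent $E_2$-map from $\mathcal K_d^{fr}$, with Budney's action, to $\widetilde{AM}{}_n^{fr}$, with the Koytcheff–Zhang action, whose underlying map is homotopic to evaluation. One bimodule serves for all $n$, and the maps commute strictly with the projections of the tower.*

The compatibility of homology operations in [KZ, Theorem A] follows by restricting to one arity at a time.

**Theorem 2.** *Let $n\ge1$.*

*(a) If $K,K'\in\mathcal K(M)$ have the same image in $\pi_0T_n\mathcal K(M)$, then $K-K'\in\mathcal V_n$. Thus every invariant of type $\le n-1$, with values in any abelian group, factors through $\pi_0T_n\mathcal K(M)$.*

*(b) The map $\pi_0\mathcal K/\!\sim_n\ \to\pi_0T_n\mathcal K$ is an isomorphism. Hence $\pi_0ev_n$ is the universal additive invariant of type $\le n-1$ over $\mathbb Z$.*

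**Corollary 3.** *For $d=3$ and $n\ge2$, the monoid of components of the cactus algebra $\widetilde{AM}{}_n^{fr}$ is the group $\mathbb Z\times(\pi_0\mathcal K/\!\sim_n)$.*

The results of [Ko, BH] on injectivity come from vanishing of differentials in the spectral sequence of the tower. We neither use nor prove its integral collapse. Instead, a general position argument shows that finite type invariants factor through a sufficiently high stage. Kosanović's realization theorem then lowers the stage to $n$.

Section 2 proves Theorem 1. Sections 3 and 4 prove Theorem 2, independently of Section 2 and with their own notation.

## 2. Evaluation is a coherent E₂-map

The bimodule will be a partial compactification of the space of overlapping intervals. In it, intervals may become infinitesimal or infinitely far apart.

### 2.1 The two actions

Let $\mathcal G$ be the space of smooth self-embeddings of $\mathbb R\times\mathbb R^{d-1}$ that fix every $(x,y)$ with $|x|\ge1$. Give it the weak $C^\infty$ topology.

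Suppose $c\in\mathcal C(m)$ has horizontal projections $L_i$, viewed as affine maps. Budney's formula composes the maps $(L_i\times \mathrm{id})f_i(L_i\times\mathrm{id})^{-1}$, with lower squares to the left. It defines actions on both $\mathcal K_d^{fr}$ and $\mathcal G$.

Fix a radial diffeomorphism $h:\operatorname{int}D^{d-1}\to\mathbb R^{d-1}$ that is the identity near $0$. Conjugation by $\mathrm{id}\times h$ is a strict $\mathcal C$-map $\mathcal K_d^{fr}\to\mathcal G$. We work with $\mathcal G$.

A cactus $C\in\mathcal P(k)$ is given by its lobe parametrizations $\pi_1,\dots,\pi_k$, which are nondecreasing surjections $I\to I$. Operadic composition is composition of these maps [Sa, §4], [KZ, §2.3]. The open intervals $H_\nu=\pi_\nu^{-1}(-1,1)$ are pairwise disjoint or nested. If $H_\mu\subsetneq H_\nu$, we say that $\mu$ *lies over* $\nu$. Then $\pi_\nu$ is constant on $H_\mu$.

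Call a two-lobed cactus *basic* if lobe 2 lies over lobe 1. In that case write $H_2=(\alpha,\beta)$ and $\pi_1[\alpha,\beta]=\{\tau\}$, where $-1<\tau<1$. Removing a lobe with nothing over it shows inductively that $\mathcal P(2)$ generates $\mathcal P$. Basic cacti and their relabellings are dense in $\mathcal P(2)$.

Let $X$ be the space of pairs of maps
$$v:\{(s,t)\in I^2:s\le t\}\to S^{d-1},\qquad A:I\to GL_d$$
with these properties:

- $A(\pm1)=\mathrm{Id}$ and $v(-1,t)=v(t,1)=e_1$;
- $v(t,t)$ is the direction of $A(t)e_1$;
- for $t_1\le\dots\le t_n$, the tuple $(v(t_i,t_j))_{i<j}$ lies in the Kontsevich space, the closure of the set of direction tuples of configurations in $\mathbb R^d$.

This is the totalization of the framed Kontsevich operad. Sampling $(v,A)$ at $n$ points gives maps $X\to\widetilde{AM}{}_n^{fr}$ that commute with the projections. They embed $X$ as a closed subspace of $\prod_n\widetilde{AM}{}_n^{fr}$.

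For a basic cactus, the action of [KZ, §4.1] inserts the second configuration into the first. On two elements of $X$ it reads
$$A(t)=A^1(\pi_1t)A^2(\pi_2t),\qquad
v(s,t)=\begin{cases}\text{direction of }A^1(\tau)\,v^2(\pi_2s,\pi_2t),& s,t\in[\alpha,\beta],\\ v^1(\pi_1s,\pi_1t),&\text{otherwise.}\end{cases}\tag{1}$$
So $X$ is a $\mathcal P$-subalgebra of the product. It suffices to construct a coherent map $\mathcal G\to X$.

### 2.2 The bimodule

Let $\overline{\mathbb R}=[-\infty,\infty]$. Let $\mathrm{Mon}$ be the space of continuous nondecreasing surjections $I\to\overline{\mathbb R}$, with the sup metric coming from an increasing homeomorphism $\overline{\mathbb R}\cong I$. In $\mathrm{Mon}$, pointwise convergence implies convergence.

Let $Z^0(m)\subset\mathrm{Mon}^m$ consist of the tuples
$$\rho_i=(\gamma-x_i)/\ell_i,$$
where $\gamma\in\mathrm{Mon}$ is a homeomorphism, $x_i\in\mathbb R$ and $\ell_i>0$. The data $(\gamma,x,\ell)$ are unique up to an increasing affine change of coordinate. With the normalization $x_1=0$, $\ell_1=1$, they identify $Z^0(m)$ with a convex set. Let $Z(m)$ be the closure of $Z^0(m)$.

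For $\rho\in Z(m)$, the *support* of $i$ is $\rho_i^{-1}[-1,1]$. The *overlap graph* joins two indices if their supports meet. By compactness, the overlap graphs of nearby points are subgraphs of that of $\rho$.

Say that $i$ *carries* $j$ if $\rho_i$ is finite on the support of $j$. This is an open condition, and it always holds on $Z^0(m)$. Where it holds, the function $\lambda_{ij}=\ell_j/\ell_i$ extends continuously from $Z^0(m)$. Indeed, choose $t_\pm$ with $\rho_j(t_\pm)=\pm1$ at a given point. Near that point the extension is
$$\lambda_{ij}=\frac{\rho_i(t_+)-\rho_i(t_-)}{\rho_j(t_+)-\rho_j(t_-)}\in[0,\infty).$$

Let $\mathcal B(m)$ be the set of triples $(\rho,a,o)$, where

- $\rho\in Z(m)$ and $a\in(0,\infty)^m$;
- $o$ is an acyclic orientation of the overlap graph, such that $i$ carries $j$ whenever $i\to j$.

The $a_i$ will be aspect ratios. Restricting $o$ to nearby overlap graphs defines local sections of $\mathcal B(m)\to Z(m)\times(0,\infty)^m$. Their images form a basis for a topology in which this projection is a local homeomorphism. The topology need not be Hausdorff, which is harmless.

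Let $\mathcal B^0(m)$ be the dense subspace lying over $Z^0(m)$. The group $\Sigma_m$ acts freely on $\mathcal B(m)$, because $o$ totally orders any set of indices with equal $\rho_i$. Fix $u=(\gamma_0,1)\in\mathcal B^0(1)$.

**Right action.** Suppose $c_i\in\mathcal C$ has horizontal projections $L_{ik}$ with slopes $\ell_{ik}$. Set
$$\rho_{ik}=L_{ik}^{-1}\rho_i,\qquad a_{ik}=a_i/\ell_{ik}.$$
This preserves $Z^0$, and hence $Z$. The support of $ik$ lies in that of $i$. Orient edges between different blocks using $o$, and edges within a block from the lower square to the higher. The result is acyclic. The carrying condition holds because $\rho_{ik}$ is finite exactly where $\rho_i$ is.

**Left action.** For $C=(\pi_\nu)$ and $b^\nu=(\rho^\nu,a^\nu,o^\nu)$, set
$$\rho_{\nu i}=\rho_i^\nu\circ\pi_\nu,\qquad a_{\nu i}=a_i^\nu .$$
Keep the orientations within blocks. If supports from blocks $\nu\neq\mu$ meet, then $H_\nu$ meets $H_\mu$, so one lobe lies over the other. Say $\mu$ lies over $\nu$, and orient the edge $\nu i\to\mu j$. The result is acyclic. Also $\rho_{\nu i}$ is constant and finite on the support of $\mu j$, so the carrying condition holds.

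We must check that the new tuple lies in $Z$. By generation and density, assume that $C$ is basic and $\rho^1,\rho^2\in Z^0$. Choose coordinates with $\gamma^1(\tau)=0$, and put
$$\gamma_\varepsilon=\gamma^1\pi_1+\varepsilon\arctan(\varepsilon\,\gamma^2\pi_2).$$
This is a homeomorphism $I\to\overline{\mathbb R}$. As $\varepsilon\to0$, we have $\gamma_\varepsilon\to\gamma^1\pi_1$ and $\gamma_\varepsilon/\varepsilon^2\to\gamma^2\pi_2$. The new tuple is therefore the limit of the elements
$$\Big((\gamma_\varepsilon-x_i^1)/\ell_i^1,\ (\gamma_\varepsilon/\varepsilon^2-x_j^2)/\ell_j^2\Big)_{i,j}\in Z^0 .$$

Both actions are continuous, since an edge that survives a small perturbation keeps its orientation. They are associative and commute with each other. On $\rho$ they are given by postcomposition and precomposition, and each edge is oriented at the outermost level at which its two indices separate. Thus $\mathcal B$ is a bimodule.

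### 2.3 Its homotopy type

The next lemma uses a classical device, going back to Eilenberg and Wilder, for pushing a space into a dense subset.

**Lemma 4.** *For every open $R\subset\mathcal B(m)$, the inclusion $R\cap\mathcal B^0(m)\to R$ is a weak equivalence.*

*Proof.* Choose a locally finite partition of unity $\{\phi_\iota\}$ on $Z(m)\times(0,1]$ and points $\rho^\iota\in Z^0(m)$, such that $\operatorname{dist}(\rho,\rho^\iota)<\varepsilon$ whenever $\phi_\iota(\rho,\varepsilon)>0$. Let $\Psi_\varepsilon(\rho)\in Z^0(m)$ have coordinates $\sum\phi_\iota\cdot(\gamma^\iota,x^\iota,\ell^\iota)$. Its $i$-th component is the weighted mean
$$\frac{\sum\phi_\iota\ell_i^\iota\rho_i^\iota}{\sum\phi_\iota\ell_i^\iota}.$$
So $\Psi_\varepsilon(\rho)$ is within $\varepsilon$ of $\rho$, and $\Psi$ extends continuously by $\Psi_0=\mathrm{id}$.

Given a map $D^k\to R$, apply $\Psi$ to its projection, keeping $a$ fixed. This homotopy lifts to $R$ for a short time, because a section of an étalé space over a closed subset of a metric space extends to a neighbourhood. The lift lies in $\mathcal B^0$ at all positive times. Hence every map $(D^k,\partial D^k)\to(R,R\cap\mathcal B^0)$ deforms through maps of pairs into $R\cap\mathcal B^0$. ∎

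**Lemma 5.** *The maps $\mathcal C(m)\to\mathcal B(m)\leftarrow\mathcal P(m)$ are weak equivalences.*

*Proof.* Let $Q$ be the space of $m$ compact intervals in $\mathbb R$ with an acyclic orientation of their intersection graph, topologized as above. Using the intervals $[x_i-\ell_i,x_i+\ell_i]$, the space $\mathcal B^0(m)$ is the product of $Q/\mathrm{Aff}^+$ with a contractible space. Also $Q\cong\mathrm{Aff}^+\times Q/\mathrm{Aff}^+$.

The space of $m$ disjoint closed rectangles in the plane is equivalent to $\mathcal C(m)$. It is an open subset of $Q\times\{m\text{-tuples of vertical intervals}\}$, with nonempty convex fibres over $Q$. Partitions of unity on discs show that its projection to $Q$ is a trivial Serre fibration. With Lemma 4, this proves that $\mathcal C(m)\to\mathcal B(m)$ is a weak equivalence.

So $\mathcal B(m)$ is a $K(PB_m,1)$, where $PB_m$ is the pure braid group. So is $\mathcal P(m)$ [Ka]. The group $PB_m$ is finitely generated and residually finite, hence Hopfian. It therefore suffices to show that $\mathcal P(m)\to\mathcal B(m)$ is onto on $\pi_1$.

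For an ordering $\sigma$, let $R_\sigma\subset\mathcal B(m)$ be the open set where the supports are disjoint and occur in the order $\sigma$. For $i,j$ adjacent in $\sigma$, let $R_{\sigma;i,j}$ be the open set where

- all pairs other than $\{i,j\}$ have disjoint supports, in the order $\sigma$;
- $i\to j$ if the supports of $i$ and $j$ meet.

The intersections of these sets with $\mathcal B^0$ are convex in $(\gamma,x,\ell,a)$. By Lemma 4, the sets are weakly contractible.

Every loop in $\mathcal C(m)$ is homotopic to a product of elementary crossings, in which a square $j$ passes above an adjacent square $i$. Such a crossing maps to a path in $R_{\sigma;i,j}$ from $R_\sigma$ to $R_{\sigma'}$, where $\sigma'$ exchanges $i$ and $j$. So does the path of cacti in which lobe $j$ travels around lobe $i$ while the other lobes stay at the root. By weak contractibility, the loop is homotopic in $\mathcal B(m)$ to a loop of cacti. ∎

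### 2.4 The evaluation maps

Let $b\in\mathcal B(m)$ and $f_1,\dots,f_m\in\mathcal G$. Put $g_i=D_{a_i}f_iD_{a_i}^{-1}$, where $D_a(x,y)=(x,ay)$.

First suppose $b\in\mathcal B^0(m)$. Put
$$S_i(p)=\ell_ip+x_ie_1,\qquad G_i=S_ig_iS_i^{-1}.$$
The embedding $G_i$ preserves the slab $|x-x_i|\le\ell_i$ and is the identity outside it. So embeddings with disjoint slabs commute. Let $G$ be the composite of all the $G_i$, with $G_i$ to the left of $G_j$ whenever $i\to j$. For $-1<s<t<1$, define
$$w(s,t)=\frac{G(\gamma(t)e_1)-G(\gamma(s)e_1)}{\gamma(t)-\gamma(s)},\qquad A(t)=DG(\gamma(t)e_1).$$
These do not depend on the affine coordinate.

**Lemma 6.** *The pair $(w/|w|,A)$ extends uniquely to a continuous map $E:\mathcal B(m)\times\mathcal G^m\to X$.*

*Proof.* By density, it suffices to construct the extension near each $b_0\in\mathcal B(m)$.

*A local formula.* Choose a strict partial order $\prec$ that contains the orientation of $b_0$ and is generated by pairs $i\prec j$ with $i$ carrying $j$. The transitive closure of the orientation is one choice. For all $i\prec j$, the function $\lambda_{ij}$ extends continuously near $b_0$, by multiplying along a chain.

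For $g\in\mathcal G$ and $q,q'\in\overline{\mathbb R}\times\mathbb R^{d-1}$, put
$$N_g(q,q')=\int_0^1(Dg-\mathrm{Id})\big((1-\theta)q+\theta q'\big)\,d\theta,$$
with value $0$ if either first coordinate is infinite. This is jointly continuous. Indeed, if an endpoint has first coordinate $x$ with $|x|>1$, the integrand vanishes outside a set of measure at most $2/(|x|-1)$. It is bounded as long as the transverse coordinates are bounded. Similarly, $g-\mathrm{id}$ extends continuously by zero.

Near $b_0$, define by downward induction
$$q_i(t)=\rho_i(t)e_1+\sum_{j\succ i}\lambda_{ij}\,(g_j-\mathrm{id})(q_j(t)).$$
Put $N_i=N_{g_i}(q_i(s),q_i(t))$ and
$$\Theta(s,t)=\mathrm{Id}+\sum_{r\ge1}\ \sum_{i_1\prec\dots\prec i_r}N_{i_1}\cdots N_{i_r}.\tag{2}$$
This is continuous in $(b,f,s,t)$ for $-1\le s\le t\le1$. We claim that on $\mathcal B^0$ near $b_0$,
$$w(s,t)=\Theta(s,t)e_1,\qquad A(t)=\Theta(t,t).\tag{3}$$

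For an upward closed set $\Upsilon$ of indices, let $G_\Upsilon$ be the ordered composite over $\Upsilon$. If $j$ is minimal in $\Upsilon$, then $G_\Upsilon=G_jG'G_{\succ j}$, where the factors of $G'$ are indexed by elements incomparable with $j$. Their slabs are disjoint from that of $j$, so $(G_j-\mathrm{id})\circ G'=G_j-\mathrm{id}$. Induction gives
$$G_\Upsilon=\mathrm{id}+\sum_{j\in\Upsilon}(G_j-\mathrm{id})\circ G_{\succ j}.\tag{4}$$
It follows that $S_iq_i(t)=G_{\succ i}(\gamma(t)e_1)$.

Now take the difference of (4) at $\gamma(t)e_1$ and $\gamma(s)e_1$, and apply the fundamental theorem of calculus. The difference quotient of $G_\Upsilon$ is $\Theta_\Upsilon e_1$, where
$$\Theta_\Upsilon=\mathrm{Id}+\sum_{j\in\Upsilon}N_j\Theta_{\succ j}.$$
Differentiating (4) gives the same recursion for $DG_\Upsilon$, with $s=t$. Expanding the recursion gives (2), and proves (3).

*Nondegeneracy.* Locally in $(b,f)$, the transverse coordinates of all $q_i(t)$ are bounded by some $r$. Put $\Omega=\{|x|\ge1\}\cup\{|y|\le r\}$. When $G(\gamma(t)e_1)$ is computed, the input of $G_i$ either equals $S_iq_i(t)$ or lies outside the slab of $i$. In both cases it lies in $S_i\Omega$.

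There is $\kappa>0$, locally uniform in $g_i$, such that
$$|g_i(p)-g_i(p')|\ge\kappa|p-p'|,\qquad |Dg_i(p)\xi|\ge\kappa|\xi|\qquad(p,p'\in\Omega).$$
To see this, note that on $\Omega$ the map $g_i-\mathrm{id}$ is bounded and vanishes off a compact set. The first estimate is then clear if both points are outside that set, or if they are far apart. The remaining cases of both estimates take place in a fixed compact ball. There an embedding and all $C^1$-close maps are uniformly bi-Lipschitz.

These estimates are invariant under conjugation by similarities. Hence $|w|\ge\kappa^m$ and $|A\xi|\ge\kappa^m|\xi|$, and by density the same holds for the extensions given by (3).

Finally, $\Theta=\mathrm{Id}$ if $s=-1$ or $t=1$. With (3), this gives the first two conditions defining $X$. The third is closed and holds on a dense set. ∎

*Proof of Theorem 1.* The map $E$ is $\Sigma_m$-invariant by construction.

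For the right action, it suffices to work on $\mathcal B^0$. There
$$S_{ik}D_{a_{ik}}=S_iD_{a_i}(L_{ik}\times\mathrm{id}),$$
so both sides of the required identity come from the same embedding $G$.

For the left action, it suffices to take $C$ basic and $b^1,b^2\in\mathcal B^0$. At $C\circ(b^1,b^2)$, each index of block 1 carries each index of block 2, with $\lambda=0$. In Lemma 6, use the orders of $b^1$ and $b^2$, and place all of block 1 before all of block 2. The functions $q_i$ are then those of $b^1$ and $b^2$, composed with $\pi_1$ and $\pi_2$. So (2) factors as
$$\Theta(s,t)=\Theta^1(\pi_1s,\pi_1t)\,\Theta^2(\pi_2s,\pi_2t).$$
If $s,t\in[\alpha,\beta]$, the first factor is $A^1(\tau)$. Otherwise the second factor is $\mathrm{Id}$. This is (1). With Lemma 5, we have a coherent $E_2$-map.

For $f\in\mathcal K_d^{fr}$, the underlying map records the secant directions and derivative frames of $(\mathrm{id}\times h)f$ along the axis, parametrized by $\gamma_0$. Deform $h$ to the inclusion through radial embeddings, and apply the Gram–Schmidt deformation to the frames. The latter preserves the direction of the first column. The result is the evaluation map $\iota\circ ev_n$ of [BCKS, §3], which is homotopic to $q\circ ev_n$ of [KZ, §3.2]. ∎

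## 3. Finite type invariants factor through a high stage

**Proposition 7.** *Let $N\ge1$. If $K,K'\in\mathcal K(M)$ have the same image in $\pi_0T_N\mathcal K(M)$, then $K-K'\in\mathcal V_{\lceil(N+1)/2\rceil}$.*

This is an integral counterpart of Volić's factorization. The proof applies Vassiliev's idea of stratifying singular knots to the cube of punctured knots. Related connectivity estimates for the homology tower appear in [W]. Here we also need generators for the lowest homology group.

### 3.1 Reduction to a finite-dimensional family

Let $V=\{0,\dots,N\}$. Choose open intervals $J_0,\dots,J_N$ with disjoint closures in the interior of $I$. Put $J_S=\bigcup_{j\in S}J_j$ and $B=I\setminus J_V$. All maps below agree with the fixed arc on a fixed small collar of $\partial I$, and send interior points to $\operatorname{int}M$.

Let $E_S$ be the space of embeddings $I\setminus J_S\to M$. Goodwillie's punctured knots model (see [Si, Ko]) is
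$$T_N\mathcal K(M)\simeq\operatorname*{holim}_{\varnothing\ne S\subset V}E_S,$$
with $ev_N$ given by restriction.

Let $W$ be the space of smooth maps $I\to M$ that embed $B\cup J_j$ for each $j$. These are immersions, and their only self-intersections are between distinct arcs $J_i$ and $J_j$. Let $U_S\subset W$ be the open set of maps that embed $I\setminus J_S$.

**Lemma 8.** *Restriction $\operatorname{holim}_{S\neq\varnothing}U_S\to\operatorname{holim}_{S\ne\varnothing}E_S$ is a weak equivalence.*

*Proof.* By isotopy extension, each $E_{V\setminus j}\to E_V$ is a fibration. Let $W_S$ be the fibre product of these over $E_V$, for $j\notin S$. Then $W=W_\varnothing\to W_S$ is a fibration, and $U_S$ is the preimage of $E_S\subset W_S$. So $U_S$ is a homotopy pullback, and it suffices to show that $W\to\operatorname{holim}_{S\ne\varnothing}W_S$ is a weak equivalence.

We check this on fibres over $E_V$. Let $Y_j$ be the fibre of $E_{V\setminus j}$, and let $\Delta^S$ be the simplex with vertex set $S$. The map on fibres is
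$$\prod_jY_j\longrightarrow\operatorname*{holim}_{S\ne\varnothing}\prod_{j\notin S}Y_j=\prod_j\operatorname{Map}(\Delta^{V\setminus j},Y_j).$$
It is an equivalence, since each $V\setminus j$ is nonempty. ∎

The hypothesis of Proposition 7 therefore gives a homotopy
$$\Phi:\Delta^V\times[0,1]\to W,\qquad \Phi(\Delta^S\times[0,1])\subset U_S,$$
from the constant map at $K$ to the constant map at $K'$.

Embed $M$ in a Euclidean space, and choose a tubular retraction $\pi$ onto $\operatorname{int}M$. Consider the affine space of smooth Euclidean-valued maps $g$ with the prescribed values on the collar. The conditions that $\pi g$ be defined off the collar and lie in $W$, or in $U_S$, are open. So we may replace $\Phi$ by its piecewise affine interpolation on a fine triangulation. Its image then lies in a finite-dimensional affine subspace.

Enlarge this subspace by all vector-valued polynomials of degree $<2(N+1)^3$, multiplied by a cutoff that is $1$ on $J_V$ and $0$ on the collar. Let $P$ be the open subset of the enlarged subspace on which $\pi g\in W$. Write $f_p\in W$ for the map given by $p\in P$. By Hermite interpolation:

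> **(T)** For any $r\le(N+1)^3$ distinct points of $J_V$, taking the 1-jets of $f_p$ at these points is a submersion on $P$.

Let $\Gamma(p)$ be the graph on $V$ with an edge $ij$ when $f_p(J_i)$ meets $f_p(J_j)$. The endpoints of these arcs are never double points, so having a given edge is a closed condition.

Call $S\subset V$ a *cover* of a graph if it meets every edge. Then
$$P_S:=\{p:f_p\in U_S\}=\{p: S\text{ is a cover of }\Gamma(p)\}.$$
In particular, $P_\varnothing$ parametrizes knots. We now regard $K$ and $K'$ as points of $P_\varnothing$, and $\Phi$ as a homotopy in $P$ that sends $\Delta^S\times[0,1]$ into $P_S$.

### 3.2 A chain complex

Let $\Lambda$ be the exterior algebra over $\mathbb Z$ on generators $e_j$, $j\in V$, of degree $-1$. Its differential is left multiplication by $\sum_je_j$. It has the usual basis $e_S$.

For a subspace $O\subset P$, use normalized singular chains to define the subcomplex
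$$F(O)=\bigoplus_{S\subset V}C_*(O\cap P_S)\otimes e_S\ \subset\ C_*(O)\otimes\Lambda .$$
Projection to $S=\varnothing$ is a surjective chain map $\epsilon:F(O)\to C_*(O\cap P_\varnothing)$.

**Lemma 9.** *The class $K-K'$ lies in the image of $\epsilon_*:H_0F(P)\to H_0(P_\varnothing)$.*

*Proof.* A map $\phi:\Delta^V\to P$ with $\phi(\Delta^S)\subset P_S$ gives a $(-1)$-cycle
$$\sum_{S\ne\varnothing}\eta_{|S|}\,\phi|_{\Delta^S}\otimes e_S\ \in\ \ker\epsilon,$$
where $\eta_1=1$ and $\eta_{k+1}=(-1)^k\eta_k$. By the prism operator, homotopies of such maps give homologous cycles.

If $\phi$ is constant at $K$, the cycle is $\sum_jK\otimes e_j$. This represents the image of $K$ under the connecting map $H_0(P_\varnothing)\to H_{-1}(\ker\epsilon)$. So $\Phi$ shows that the connecting map kills $K-K'$. ∎

For a graph $\Gamma$ on $V$, let $\Lambda_\Gamma\subset\Lambda$ be the subcomplex spanned by the $e_S$ with $S$ a cover of $\Gamma$.

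**Lemma 10.** *Let $O'$ be open in $O\subset P$, and suppose $\Gamma(p)=\Gamma$ for all $p\in O\setminus O'$. Then the natural map*
$$F(O)/F(O')\to C_*(O,O')\otimes\Lambda_\Gamma$$
*is a quasi-isomorphism.*

*Proof.* Filter by $|S|$. If $S$ is not a cover, then $O\cap P_S=O'\cap P_S$, and both $S$-summands vanish. If $S$ is a cover, then $O\cap P_S$ is an open neighbourhood of the closed set $O\setminus O'$, and excision applies. ∎

The next lemma is a form of the subadditivity of projective dimension for monomial ideals. We give a direct proof.

**Lemma 11.** *Let $C_1,\dots,C_r\subset V$, and let $k_1,\dots,k_r\ge0$ be integers. The subcomplex of $\Lambda$ spanned by the $e_S$ with $|S\cap C_a|\ge k_a$ for all $a$ has no homology in degrees below $-\sum k_a$.*

*Proof.* Induct on the finite set $V$. The empty case is clear. Choose $v\in V$.

If $v$ lies in no $C_a$ with $k_a>0$, then $\partial/\partial e_v$ preserves the subcomplex and contracts it.

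Otherwise, consider the subcomplex of terms with $v\in S$. It is a complex of the same kind on $V\setminus v$, shifted down by one, with $\sum k_a$ lowered by at least one. The quotient is a complex of the same kind on $V\setminus v$, with the same $k_a$. The induction hypothesis and the long exact sequence finish the proof. ∎

If $\Lambda_\Gamma$ is not acyclic, let $-c(\Gamma)$ be the lowest degree in which it has homology. Suppose the edge set of $\Gamma$ is the union of those of complete graphs on sets $C_a$ of sizes $m_a$. Then $S$ is a cover exactly when $|S\cap C_a|\ge m_a-1$ for all $a$. Hence
$$c(\Gamma)\le\sum_a(m_a-1).\tag{5}$$
In particular, $c(\Gamma)$ is at most the number $e(\Gamma)$ of edges. If $\Gamma$ has no edges, then $\Lambda_\Gamma=\Lambda$ is acyclic.

### 3.3 The strata

Call $p\in P$ *regular* if each edge of $\Gamma(p)$ accounts for exactly one intersection point, and each such point lies on exactly two arcs, with independent tangents.

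Near a regular point, (T) and the implicit function theorem give independent smooth functions $u_e$, one for each edge, such that $\Gamma(p')=\{e:u_e(p')=0\}$. All nearby points are regular. A small slice
$$D\cong(-1,1)^{e(\Gamma(p))}$$
through $p$, with coordinates $u_e$, will be called a *normal cube*. Its open orthants represent the resolutions of the singular knot $f_p$.

**Lemma 12.** *Suppose $\Lambda_\Gamma$ is not acyclic, and put $c=c(\Gamma)$ and $Z=\{p:\Gamma(p)=\Gamma\}$. Let $Z'\subset Z$ be the set of regular points if $c=e(\Gamma)$, and the empty set otherwise. Then $Z\setminus Z'$ is contained in finitely many smooth images of manifolds of dimension at most $\dim P-c-1$.*

*Proof.* Let $p\in Z$, and choose one intersection point for each edge. This gives distinct points $y_1,\dots,y_r\in M$. Let $C_a$ be the set of all arcs through $y_a$, and put $m_a=|C_a|$. The complete graphs on the $C_a$ have union $\Gamma$, so (5) applies.

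Consider the set of tuples $(p',(t_{a,j}))$, with distinct $t_{a,j}\in J_j$ for $j\in C_a$, such that $f_{p'}(t_{a,j})$ depends only on $a$. Its projection to $P$ contains $p$. By (T), it is a manifold of dimension
$$\dim P+\sum m_a-3\sum(m_a-1)=\dim P-\sum(2m_a-3).$$

If some $m_a\ge3$, then $\sum(2m_a-3)>\sum(m_a-1)\ge c$, as required.

Otherwise $r=e(\Gamma)\ge c$, and the dimension is $\dim P-r$. This suffices unless $r=c$. In that case a point $p\notin Z'$ has either a further intersection point or dependent tangents at some $y_a$. By (T), imposing this lowers the dimension by one or by two, respectively.

Only finitely many combinatorial types occur. ∎

**Lemma 13.** *The group $H_0F(P)$ is generated by the images of the groups $H_0F(D)$, where $D$ ranges over normal cubes.*

*Proof.* List the graphs on $V$ as $\Gamma_1,\Gamma_2,\dots$, in order of nondecreasing number of edges. The sets
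$$O_r=\{p:\Gamma(p)\in\{\Gamma_1,\dots,\Gamma_r\}\}$$
form a finite open filtration of $P$. By exactness and induction, it suffices to show that $H_0(F(O_r)/F(O_{r-1}))$ is generated by the images of $H_0F(D)$ for normal cubes $D\subset O_r$.

Put $\Gamma=\Gamma_r$. By Lemma 10 we may assume that $\Lambda_\Gamma$ is not acyclic. Use the notation of Lemma 12.

The set $Z\setminus Z'$ is closed in $O_r$. By Lemma 12 and general position, the homology of $O_r$ relative to the complement of this set vanishes in degrees $\le c$. In that complement, $Z'$ is a closed submanifold of codimension $c$. The Thom isomorphism and the exact sequence of the triple now give two facts:

- $H_k(O_r,O_{r-1})=0$ for $k<c$;
- $H_c(O_r,O_{r-1})$ is generated by normal cubes centred on $Z'$.

By Lemma 10 and the Künneth theorem,
$$H_0\big(F(O_r)/F(O_{r-1})\big)=H_c(O_r,O_{r-1})\otimes H_{-c}(\Lambda_\Gamma).$$
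This group is therefore generated by the images of the groups
$$H_c(D,D\setminus0)\otimes H_{-c}(\Lambda_\Gamma)=H_0\big(F(D)/F(D\setminus0)\big).$$

It remains to lift these classes to $H_0F(D)$. For this it suffices that $H_{-1}F(D\setminus0)=0$. Filter $D\setminus0$ by graphs in the same way. The stratum of a graph $\Gamma'$ is a submanifold of codimension $e(\Gamma')$. By Lemma 11, $\Lambda_{\Gamma'}$ has no homology below degree $-e(\Gamma')$. By Lemma 10, no filtration quotient has homology in negative degrees. Hence neither does $F(D\setminus0)$. ∎

### 3.4 Proof of Proposition 7

By Lemmas 9 and 13, it suffices to show that for every normal cube $D$, the image of $H_0F(D)$ in $\mathbb Z[\pi_0\mathcal K(M)]$ lies in $\mathcal V_{\lceil(N+1)/2\rceil}$.

Let $\Gamma$ be the graph at the centre of $D$. The group $H_0(D\cap P_\varnothing)$ is free on the orthants. It has another basis, indexed by sets $A$ of edges of $\Gamma$:
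$$b_A=\bigotimes_{e\in A}([+]-[-])\ \otimes\ \bigotimes_{e\notin A}[+].$$
Up to sign, $b_A$ maps to the alternating sum of resolutions of a singular knot with $|A|$ double points. So it maps into $\mathcal V_{|A|}$.

For $j\in V$, the set $D\cap P_{\{j\}}$ is defined by $u_e\ne0$ for the edges $e$ not containing $j$. The map
$$H_0(D\cap P_\varnothing)\to H_0(D\cap P_{\{j\}})$$
therefore kills $b_A$ if some edge of $A$ contains $j$. It sends the remaining $b_A$ to linearly independent elements.

Let $z$ be a $0$-cycle of $F(D)$. The $e_j$-component of the cycle equation says that $\epsilon(z)$ vanishes in $H_0(D\cap P_{\{j\}})$. This holds for every $j$. So $\epsilon(z)$ is an integral combination of those $b_A$ for which the edges of $A$ meet all $N+1$ vertices. Each such $A$ has $|A|\ge(N+1)/2$. ∎

## 4. Proofs of Theorem 2 and Corollary 3

We use the following published results, for $k\ge1$.

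* **(R1)** If $K\sim_kK'$ in $M$, then $K-K'\in\mathcal V_k$ [H, §6].
* **(R2)** For $M=I^3$ the converse holds. Moreover, $\pi_0\mathcal K\to\pi_0\mathcal K/\!\sim_k$ is the universal additive invariant of type $\le k-1$ (Goussarov and Habiro; [H, Theorems 1.1 and 6.17]).
* **(R3)** The map $ev_k$ induces a homomorphism $\pi_0\mathcal K/\!\sim_k\ \to\pi_0T_k\mathcal K$ [BCKS], which is surjective [Ko].
* **(R4)** Let $K\in\mathcal K(M)$, and suppose $x\in\pi_0T_{k+1}\mathcal K(M)$ projects to $[ev_kK]$. Then $x=[ev_{k+1}K^*]$ for some $K^*\sim_kK$.

Statement (R4) is a direct consequence of the main theorem of [Ko], stated in the introduction there. For an arbitrary base knot $K$, that theorem identifies the components of the fibre of $T_{k+1}\to T_k$ over $ev_kK$ with a group of decorated trees. It realizes every element of this group by capped grope cobordisms of degree $k$ starting at $K$.

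*Proof of Theorem 2.* (a) Suppose $[ev_nK]=[ev_nK']$. We construct knots $K_n=K,\ K_{n+1},\dots,K_{2n}$ with
$$[ev_kK_k]=[ev_kK'],\qquad K_{k+1}\sim_kK_k .$$
Given $K_k$, apply (R4) with base knot $K_k$ and $x=[ev_{k+1}K']$ to obtain $K_{k+1}$.

By (R1), each $K_k-K_{k+1}$ lies in $\mathcal V_k\subset\mathcal V_n$. By Proposition 7 with $N=2n$, we have $K_{2n}-K'\in\mathcal V_{n+1}$. Adding these gives $K-K'\in\mathcal V_n$.

(b) The homomorphism in (R3) is surjective. It is injective by (a) and (R2). Universality then follows from (R2). ∎

*Proof of Corollary 3.* The functor of framed embeddings is the homotopy pullback of embeddings and framed immersions over immersions. Both immersion functors have degree one. Also $T_2\mathcal K$ is contractible [BCSS]. So for $n\ge2$,
$$T_n\mathcal K_3^{fr}\simeq T_n\mathcal K\times T_2\mathcal K_3^{fr},\qquad T_2\mathcal K_3^{fr}\simeq\Omega SO(2)\simeq\mathbb Z.$$
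Changing the framing of a knot translates the last factor. By (R3), the map $\pi_0\mathcal K_3^{fr}\to\pi_0T_n\mathcal K_3^{fr}$ is therefore onto. By Theorem 1 it takes connected sum to the cactus product. Hence both projections above are homomorphisms on $\pi_0$. The framed unknots identify the second factor with the group $\mathbb Z$, and Theorem 2(b) identifies the first. ∎
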